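\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CM}{\mathcal C_M}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Si}{Si}
\numberwithin{equation}{section}
\title{Maximal growth of Hilbert transforms along variable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B20. Secondary 42B25, 26E10, 44A12.}
\keywords{Singular Radon transform, Stein--Wainger integral,
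Denjoy--Carleman class, quasianalyticity, vector field}

\begin{document}
\begin{abstract}
We prove sharp $L^p$ bounds, $1<p<\infty$, for Hilbert transforms along
variable curves in $\R^n$, with no assumption of curvature, convexity or
group invariance. For a polynomial family of degree $d$ the norm is
$O(\log d)$. This extends the theorem of Stein--Wainger and Parissis from
a scalar integral to singular Radon transforms. In every
nonquasianalytic Denjoy--Carleman class $\CM$, the optimal growth at
frequency $\lambda$ is $\inf_N(\log\lambda+\log M_N)/N$. In every
regular quasianalytic class the Hilbert transform and the maximal
function are bounded, which extends the real-analytic theorem of Stein
and Street for curves. In particular, no regular class has an optimal
rate strictly between $1$ and $\log\log\lambda$, and the conjectures of
Zygmund and Stein hold in all dimensions for vector fields in regular
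quasianalytic classes.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $Q=[-1,1]^n$. A \emph{family of curves} is a smooth map
$\gamma(t,x)=\gamma_t(x)$ from $[-2,2]\times2Q$ to $\R^n$ with
\begin{equation}\label{eq:norm}
\gamma_0(x)=x,\qquad |\partial_t\gamma|+\|D_x\partial_t\gamma\|\le\tfrac12 .
\end{equation}
The inequality is a normalization, achieved by replacing $t$ with
$\ve t$. For $f\in C^1(\R^n)$ and $x\in Q$, define
\begin{equation}\label{eq:H}
\HH_\gamma f(x)=\operatorname{p.v.}\int_{-1}^1f(\gamma_t(x))\,\frac{dt}t,
\qquad
\MM_\gamma f(x)=\sup_{0<r\le1}\frac1{2r}\int_{-r}^r|f(\gamma_t(x))|\,dt .
\end{equation}
We measure the size of $\HH_\gamma$ at frequency $\lambda\ge2$ by
\[
\NN_{\gamma,p}(\lambda)=\sup\bigl\{\|\HH_\gamma f\|_{L^p(Q)}:
\|f\|_p\le1,\ \operatorname{supp}\widehat f\subset\{|\xi|\le\lambda\}\bigr\}.
\]
Splitting the integral at $|t|=1/\lambda$ gives
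$\NN_{\gamma,p}(\lambda)=O(\log\lambda)$. The problem is to find how far
the regularity of $\gamma$ alone improves this bound. Throughout,
$1<p<\infty$, and $a\approx b$ means that $a/b$ lies between two positive
constants.

The simplest family is $\gamma_t(x)=x+\psi(t)$ on the line. Its
multiplier is
\[
m_\psi(\lambda)=\operatorname{p.v.}\int_{-1}^1e^{i\lambda\psi(t)}\,\frac{dt}t .
\]
For polynomials of degree $d$, Stein and Wainger \cite{sw70} bounded
$m_\psi$ in terms of $d$ alone, and Parissis \cite{pa08} found the
optimal order $\log d$. Zhang and Zhu \cite{zz} determined the optimal
growth of $m_\psi$ in every Denjoy--Carleman class, and showed that all
phases in a class give bounded integrals exactly when the class is
quasianalytic.

For a general family there is no multiplier.
Christ--Nagel--Stein--Wainger \cite{cnsw} proved that the operators
\eqref{eq:H} are bounded on $L^p$ under a finite-type curvature
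condition. Flat variable curves were treated under convexity hypotheses
by Carbery--P\'erez \cite{cp99} and Seeger--Wainger \cite{sew}. Stein and
Street \cite{ss} proved boundedness for all real-analytic $\gamma$, even
with $t$ multidimensional, using a Weierstrass-type preparation theorem
and finite generation of modules of analytic vector fields. Their
theorem gives an unspecified bound $C_d$ for polynomial families of
degree $d$.

These operators govern the endpoint restriction of eigenfunctions to
submanifolds of codimension two. Wang and Zhang \cite{wz26} reduced that
problem to Hilbert transforms along variable curves. By Taylor
approximation and the Stein--Street theorem they obtained the bound
$o(\log\lambda)$ on $L^2$ for their transforms. To turn this argument
into a rate, one needs to know how $C_d$ depends on $d$.

The case $\gamma_t(x)=x+tv(x)$ is the subject of the conjectures of
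Zygmund and Stein on Lipschitz vector fields. Bourgain \cite{bo89}
bounded $\MM_\gamma$ for analytic fields in the plane. For recent results
on Lipschitz fields, including Stein's conjecture in the plane, see
\cite{oai,zyg}.

\subsection{Main results}

The logarithmic bound of Parissis holds for all variable curves.

\begin{theorem}\label{thm:poly}
Let $\gamma$ be a family of curves that is polynomial in $(t,x)$ of
degree at most $d$, where $d\ge2$. Then
\[
\|\HH_\gamma f\|_{L^p(Q)}\le C_{n,p}\,(\log d)\,\|f\|_p .
\]
The order $\log d$ is optimal for every $n$ and $p$.
\end{theorem}

Let $M=(M_N)_{N\ge0}$ be positive and log-convex, with $M_0=1$. We write
$\gamma\in\CM$ if $|\partial^\alpha\gamma|\le K^{|\alpha|+1}M_{|\alpha|}$
for some $K$ and all $\alpha$. The class is quasianalytic if and only if
$\sum_N M_{N-1}/M_N=\infty$ \cite[Theorem~1.3.8]{hor1}. We call it
\emph{regular} if $M_N/N!$ is log-convex. This is the usual condition
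ensuring that $\CM$ is closed under composition. Put
\begin{equation}\label{eq:rate}
\Omega_M(L)=\inf_{N\ge1}\frac{L+\log M_N}{N}.
\end{equation}

\begin{theorem}\label{thm:dc}
Let $\gamma\in\CM$ be a family of curves.
\begin{enumerate}
\item If $\CM$ is regular and quasianalytic, then $\HH_\gamma$ and
$\MM_\gamma$ are bounded from $L^p(\R^n)$ to $L^p(Q)$.
\item If $\CM$ is nonquasianalytic, then $\Omega_M(L)\ge\log L-C$,
$\Omega_M(L)=o(L)$, and for large $\lambda$
\begin{equation}\label{eq:dc}
\|\HH_\gamma f\|_{L^p(Q)}\le C\,\Omega_M(\log\lambda)\|f\|_p
+C\lambda^{-1}\|\nabla f\|_p .
\end{equation}
In particular $\NN_{\gamma,p}(\lambda)=O(\Omega_M(\log\lambda))$. For
$n\ge2$, there is a single family $\gamma\in\CM$ with
$\NN_{\gamma,p}(\lambda)\approx\Omega_M(\log\lambda)$ along a sequence
$\lambda\to\infty$, for every $p$.
\end{enumerate}
\end{theorem}

Thus, for $n\ge2$, a regular class is quasianalytic if and only if all
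of its Hilbert transforms are bounded. Every smooth family lies in some
nonquasianalytic class, so $\NN_{\gamma,p}(\lambda)=o(\log\lambda)$
always holds. We do not know whether regularity can be dropped in (1).

\subsection{Consequences for specific classes}

The scalar integral $m_\psi$ can have an arbitrarily high iterate of the
logarithm as its optimal rate \cite{zz}. For variable curves these rates
disappear.

\begin{corollary}\label{cor:gevrey}
Let $n\ge2$. The optimal growth of $\NN_{\gamma,p}$ is $\log\log\lambda$
in every nonquasianalytic class with $\log M_N=O(N\log N)$, in particular
in every Gevrey class $G^s$ with $s>1$. For $M_N=e^{cN^\alpha}$, where
$c>0$ and $\alpha>1$, it is $(\log\lambda)^{1-1/\alpha}$.
\end{corollary}

\begin{corollary}\label{cor:fields}
Let $v:2Q\to\R^n$ belong to a regular quasianalytic class. For small
$\ve>0$, the operators
\[
\operatorname{p.v.}\int_{-\ve}^{\ve}f(x+tv(x))\,\frac{dt}t,\qquad
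\sup_{0<r\le\ve}\frac1{2r}\int_{-r}^r|f(x+tv(x))|\,dt
\]
are bounded from $L^p(\R^n)$ to $L^p(Q)$.
\end{corollary}

\subsection*{Organization of the paper}
A curve of high degree can be almost stationary at one scale after moving
substantially at smaller scales, and averaging over it then has no
smoothing effect. In Section~\ref{sec:scales} we show that, at each
point, such scales have logarithmic measure $O(\log d)$. In
Section~\ref{sec:smoothing} we prove a smoothing estimate at all other
scales, with constants polynomial in $d$. Section~\ref{sec:poly} combines
these facts to prove Theorem~\ref{thm:poly} and Theorem~\ref{thm:dc}(1).
Section~\ref{sec:dc} treats nonquasianalytic classes and proves the
corollaries.

\section{Exceptional scales}\label{sec:scales}

In Sections~\ref{sec:scales}--\ref{sec:poly} we treat two cases together.
In the \emph{polynomial case}, $\gamma$ is as in Theorem~\ref{thm:poly},
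and the constants $C,c>0$ depend only on $n$ and, in $L^p$ estimates, on
$p$. In the \emph{quasianalytic case}, $\gamma$ is as in
Theorem~\ref{thm:dc}(1), we set $d=2$, and constants may also depend on
$\gamma$. We work at scales $|t|\le3a$, where $a=d^{-C}$ is sufficiently
small. All points that occur stay in a fixed compact subset of the
interior of $2Q$.

\subsection{Definable sets and the velocity field}

In the polynomial case, we call a set or function \emph{definable} if it
is given by a first-order formula over the reals with at most $C$
variables and at most $C$ polynomials of degree at most $Cd$. In the
quasianalytic case we use the structure generated by the restricted
functions of the class. By Rolin--Speissegger--Wilkie \cite{rsw} it is
o-minimal and polynomially bounded. In both cases, the proof uses only
finitely many formulas built from $\gamma$ and its derivatives, and all
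bounds are uniform in their real parameters.

\begin{lemma}\label{lem:tame}
A definable subset of $\R$ has at most $d^C$ components. A definable
function on an interval is $C^1$ and monotone between consecutive points
of a set of at most $d^C$ points. If $F:[0,3]\to\R$ is definable and
$K\ge1$, then
\begin{equation}\label{eq:bern}
|\{|F'|>K|F|\}|\le d^C/K .
\end{equation}
\end{lemma}

\begin{proof}
The first two assertions follow from cylindrical decomposition in a
bounded number of variables \cite[Chapter~11]{bpr}, or from o-minimality.

For \eqref{eq:bern}, we first find at most $d^C$ functions
$\phi(s)=c_\phi\prod_i|s-\zeta_i|^{q_i}$, with
$\sum_i(1+|q_i|)\le d^C$, such that $|\log|F/\phi||\le C\log d$ for one
of them at almost every point where $F\ne0$. In the polynomial case, $F$
satisfies a nontrivial polynomial equation $\sum_j a_j(s)F^j=0$ of degree
at most $d^C$. Its two largest terms agree up to a factor $d^C$, so we
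may take the functions $|a_i/a_j|^{1/(j-i)}$. In the quasianalytic case,
the preparation theorem \cite[Theorem~2.1]{ds} gives $F=c|s-\zeta|^qu$
with $|u-1|<1/2$ on each of boundedly many pieces, with $q$ in a fixed
finite set.

Remove intervals of total length $d^C/K$ about the points $\Re\zeta_i$ so
that $|\phi'/\phi|\le K/2$ elsewhere. What remains of the set in
\eqref{eq:bern} consists of at most $d^C$ intervals, on each of which
every $\log|F/\phi|$ is monotone with derivative at least $K/2$ in
modulus. Each such interval therefore has length at most $d^C/K$.
\end{proof}

Let $g_t$ be either $\gamma_t$ or $\gamma_t^{-1}$, and define
\begin{equation}\label{eq:W}
W_t(y)=(Dg_t(y))^{-1}\partial_tg_t(y),\qquad\text{so that}\qquad
\partial_t(u\circ g_t)=W_t\cdot\nabla(u\circ g_t).
\end{equation}
Given $B$ and $N_0$, consider the condition
\begin{equation}\label{eq:good}
\sup_{|\tau|\le|s|/B}|\xi\cdot W_\tau(y)|
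\le B\sum_{j\le N_0}|s^j\,\xi\cdot\partial_s^jW_s(y)|
\qquad\text{for all }\xi\in\R^n .
\end{equation}
By duality, it says that each such $W_\tau(y)$ is a combination of the
vectors $s^j\partial_s^jW_s(y)$ with coefficients bounded by $B$. Let
$E_g(y)$ be the set of $s\in(0,a]$ such that \eqref{eq:good} fails at $s$
or at $-s$. This is a definable condition on $(s,y)$.

\begin{proposition}\label{prop:scales}
There are $N_0\le C$ and $1\le B\le d^C$ such that
$\int_{E_g(y)}ds/s\le C\log d$ for all $y\in\frac32Q$.
\end{proposition}

\subsection{Spaces of holomorphic functions}

The difficulty is that $E_g(y)$ must serve for all $\xi$ at once. We
regard a function $F$ holomorphic near the closed unit disc as a function
of $w=\log t$, and in this subsection derivatives are taken in $w$. For
$x\le0$, let $\|F\|_x$ be its $L^2$ mean on $\Re w=x$, and put
\[
\rho(F,x)=\log\frac{\|F\|_x}{\|F\|_{x-1}},\qquad
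|F|_x=\sum_{j\le n}|F^{(j)}(x)| .
\]
Since $\log\|F\|_x$ is convex and nondecreasing, $\rho(F,x)$ is
nonnegative and nondecreasing in $x$.

\begin{lemma}\label{lem:wronsk}
Let $U$ be a space of such functions of dimension $q\le n$, and let
$J\subset(-\infty,0]$ be a bounded interval. Suppose that $\mu\ge1$ and
$0\le m\le\rho(F,x)\le\mu$ for $0\ne F\in U$ and $x\in J$. Let $0<\ve<1$.
For all $x\in J$ outside a set of measure $C_\ve$, there are
$\nu_1,\dots,\nu_q\in[m-\ve\mu,C\mu]$ such that, for $F\in U$ and
$0\le k\le n$,
\begin{gather}
\|F\|_x\le e^{C\mu}|F|_x,\label{eq:crude}\\
\Bigl|\partial^k\prod_{l\le q}(\partial-\nu_l)F(x)\Bigr|
\le\ve\sum_{j<k+q}\mu^{k+q-j}|F^{(j)}(x)| .\label{eq:ode}
\end{gather}
\end{lemma}

\begin{proof}
We discard intervals of bounded length at the ends of $J$ as needed. Fix
a basis $F_1,\dots,F_q$. Let $\omega_l$ be the Wronskian of
$F_1,\dots,F_l$, and let $v_l(x)=\|F_1\wedge\dots\wedge F_l\|_x$, with
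$\omega_0=v_0=1$. The ratio $v_l/v_{l-1}$ is the distance from $F_l$ to
the span of its predecessors. Its logarithm therefore grows by an amount
between $m$ and $\mu$ on each unit interval. Orthonormalizing the basis
does not change $|\omega_l|/v_l$, so Cauchy's estimates give
\begin{equation}\label{eq:wup}
|\omega_l(w)|\le e^{C\mu}v_l(x)\qquad(|\Re w-x|\le100).
\end{equation}

We claim that every unit interval contains an $x$ with
$|\omega_l|\ge e^{-C\mu}v_l(x)$ on the whole line $\Re w=x$. By
\eqref{eq:wup} and Cartan's minimum modulus theorem
\cite[Chapter~I, Theorem~11]{levin}, it suffices to prove this inequality
at one point above each unit interval. That is clear for $l=1$. For
$l>1$, take a line $\Re w=x$ given by the claim for $l-1$, and make the
basis orthonormal for $\|\cdot\|_x$. On this line define $c_i(w)$ by
$F_l^{(j)}=\sum_{i<l}c_iF_i^{(j)}$ for $j\le l-2$. Then
$\sum_ic_i'F_i^{(j)}$ vanishes for $j<l-2$ and equals
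$\omega_l/\omega_{l-1}$ for $j=l-2$. Hence $|c_i'|\le e^{C\mu}|\omega_l|$
and
\[
1\le\Bigl\|F_l-\sum_{i<l}c_i(x)F_i\Bigr\|_x
\le e^{C\mu}\max_{\Re w=x}|\omega_l|,
\]
which proves the claim.

Let $\phi_l(x)$ be the mean of $\log|\omega_l|$ on $\Re w=x$. By Jensen's
formula its derivative is the number $N_l(x)$ of zeros in $|t|\le e^x$.
The claim and \eqref{eq:wup} give
\begin{equation}\label{eq:jensen}
|\phi_l-\log v_l|\le C\mu,\qquad\text{and hence}\qquad N_l\le C\mu .
\end{equation}
Let $b$ be the right endpoint of the shortened interval, and write
$\omega_l=e^{\psi}\prod_i(t-z_i)$, the product being over the at most
$C\mu$ zeros in $|t|\le e^b$. By \eqref{eq:wup} and \eqref{eq:jensen},
$\Re\psi$ has mean oscillation $O(\mu)$ on $|t|=e^b$. Thus
$\psi-\psi|_{t=0}$ and its derivatives are $O(\mu e^{x-b})$ at
$x\le b-1$. For $0\ne z_i=e^{\zeta_i}$, with $|\Im\zeta_i|\le\pi$ and
$x_i=\Re\zeta_i$, the functions
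\[
\log\frac{|e^x-z_i|}{\max\{e^x,|z_i|\}},\qquad
\frac{e^x}{e^x-z_i}-\mathbf1_{x>x_i}-\frac1{x-\zeta_i}+\frac1{x-x_i+\sqrt{-1}}
\]
have bounded $L^1(dx)$ norms. For $j\ge1$, the $j$th derivative of
$e^x/(e^x-z_i)$ is $O(|x-x_i|^{-j-1})$. By the weak $(1,1)$ inequality
for the Hilbert transform, a sum of $C\mu$ terms $(x-\zeta)^{-1}$ exceeds
$\ve\mu$ in modulus only on a set of measure $C/\ve$. The integral of
$\sum_i|x-x_i|^{-j-1}$ outside the $1/\mu$-neighborhoods of the $x_i$ is
$O(\mu^{j+1})$. Chebyshev's inequality now shows that, outside a set of
measure $C_\ve$,
\begin{equation}\label{eq:logder}
|\omega_l(x)|\ge e^{-C\mu}v_l(x),\qquad
\Bigl|\frac{\omega_l'}{\omega_l}-N_l\Bigr|\le\ve\mu,\qquad
\Bigl|\partial^j\frac{\omega_l'}{\omega_l}\Bigr|\le\ve\mu^{j+1}
\quad(1\le j\le2n).
\end{equation}
The first inequality for $l=q$ and Cramer's rule give \eqref{eq:crude}.

Put $\nu_l=N_l(x)-N_{l-1}(x)$ and $R=\lceil1/\ve\rceil$. Outside another
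set of measure $C_\ve$ we have $N_l(x+R)-N_l(x)\le\ve\mu$ for all $l$.
Then \eqref{eq:jensen} gives
$N_l(x)=R^{-1}\log(v_l(x+R)/v_l(x))+O(\ve\mu)$, so
$\nu_l\ge m-C\ve\mu$. Finally, the classical Frobenius factorization
reads
\[
(\partial-h_q)\cdots(\partial-h_1)F=0\quad(F\in U),\qquad
h_l=\omega_l'/\omega_l-\omega_{l-1}'/\omega_{l-1}.
\]
Differentiate it $k$ times, insert \eqref{eq:logder}, and replace $\ve$
by $\ve/C$ to obtain \eqref{eq:ode}.
\end{proof}

The loss in \eqref{eq:crude} is exponential. We remove it by separating
functions with different rates of growth.

\begin{lemma}\label{lem:record}
Let $\dim V\le n$ and $D\ge2$, and suppose that $\rho(F,0)\le D$ for
$0\ne F\in V$. Then, for all $x\le0$ outside a set of measure $C\log D$,
\begin{equation}\label{eq:record}
\|F\|_{x-C}\le D^C|F|_x\qquad(F\in V).
\end{equation}
\end{lemma}

\begin{proof}
The functions
$m_l(x)=\min_{\dim U=l}\max_{0\ne F\in U}\rho(F,x)$, with $U\subset V$,
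are continuous and nondecreasing, with values in $[0,D]$. Any bounded
part of the half-line is covered by $C\log D$ intervals $J=[b_0,b_1]$ on
which each $1+m_l$ changes by a factor at most $2$. It suffices to prove
\eqref{eq:record} on each $J$ outside a set of measure $C$.

Put $\mu_l=1+m_l(b_1)$ and $\mu_0=1$. The min--max principle at $b_1$
gives nested subspaces $U_l$ of dimension $l$ with $\rho\le\mu_l$ on $J$.
At $b_0$ it gives subspaces $U^l$ of codimension $l$ with
$\rho\ge\mu_{l+1}/2-1$ on $J$. We prove \eqref{eq:record} for $F\in U_r$
by induction on $r$. The constants $8\le A_1\le A_2\le\cdots$ below are
chosen successively.

Let $l<r$ be the largest index with $\mu_{l+1}\ge A_{r-l}\mu_l$. If there
is none, then $\mu_r\le C$ and \eqref{eq:crude} suffices. Otherwise put
$q=r-l$, $\mu=\mu_r$ and $\kappa=(4A_1\cdots A_{q-1})^{-1}$. On
$U'=U_r\cap U^l$ we have $\max\{\kappa\mu,2\mu_l\}\le\rho\le\mu$. Hence
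$U_r=U_l\oplus U'$ and $\dim U'=q$.

Apply Lemma~\ref{lem:wronsk} to $U'$ with $\ve\le\kappa/2$. For $G\in U'$
put $u_j=\mu^{-j}|G^{(j)}(x)|$. Since
$\prod_i(\nu_i/\mu)\ge(\kappa/2)^q$, \eqref{eq:ode} gives
\[
u_k\le C_\kappa\sum_{j=1}^qu_{k+j}+C_\kappa\ve\sum_{j<k+q}u_j .
\]
Use this for $k,k-1,\dots,0$ in turn. If $\ve=\ve(\kappa)$ is small, the
last terms are absorbed, and $u_k\le C_\kappa\sum_{j=1}^qu_{k+j}$. By
duality there are numbers $|b_{kj}|\le C_\kappa$ such that the
functionals
\[
\ell_k(F)=F^{(k)}(x)-\sum_{j=1}^qb_{kj}\mu^{-j}F^{(k+j)}(x),\qquad0\le k<l,
\]
vanish on $U'$.

Write $F=G_0+G$ with $G_0\in U_l$ and $G\in U'$. If $l\ge1$, put
$\sigma=\max_{k<l}\mu_l^{-k}|G_0^{(k)}(x)|$. Applying \eqref{eq:ode} to
$U_l$ gives $|G_0^{(j)}(x)|\le C\mu_l^j\sigma$ for $j\le n$. Since
$\ell_k(G_0)=\ell_k(F)$,
\[
\sigma\le C_\kappa|F|_x+C_\kappa(\mu_l/\mu)\sigma
\le C_\kappa|F|_x+C_\kappa A_q^{-1}\sigma .
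\]
As $\kappa$ does not depend on $A_q$, we may take $A_q\ge2C_\kappa$. Thus
$|G_0|_x+|G|_x\le D^C|F|_x$, which is also true when $l=0$. The induction
hypothesis bounds $G_0$. For $x\ge b_0+C'$, \eqref{eq:crude} gives
$\|G\|_{x-C'}\le e^{C\mu-C'\kappa\mu}|G|_x\le|G|_x$ when $C'$ is a large
integer.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:scales}}

In the polynomial case, the Bernstein--Walsh inequality bounds
$\partial_t\gamma$ and $D_x\partial_t\gamma$ by $C$ within complex
distance $d^{-2}$ of their domain. Hence $W_t(y)$ is holomorphic in
$|t|\le3a$, by the contraction principle when $g=\gamma^{-1}$. Let
$F\ne0$ be in the complex span of its components. The function
$\Phi(\sigma)=\max_{|t|=\sigma a}|F|$ is definable, so \eqref{eq:bern}
gives $\sigma\in[1,2]$ with $\Phi'(\sigma)\le d^C\Phi(\sigma)$. By the
three circles theorem, $\Phi(1)\le e^{d^C}\Phi(e^{-2})$.
Lemma~\ref{lem:record} therefore applies to the functions
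$F(\pm ae^w)$ with $D=d^C$. It gives the proposition with $N_0=n$.

In the quasianalytic case, write $F_u(t)=\xi\cdot W_t(y)$, where
$u=(y,\xi)$ ranges over $\frac32Q\times S^{n-1}$. We claim that for every
$m\ge0$ and $0<r\le a$,
\begin{equation}\label{eq:remez}
\|F_u\|_{C^m[-a,a]}\le C_{m,r}\sup_{|t|\le r}|F_u(t)|
\qquad\text{uniformly in }u.
\end{equation}
Otherwise, curve selection \cite[Section~5]{rsw} gives a definable curve
$u(\theta)$, smooth near $\theta=0$, along which $F_u\not\equiv0$ and the
ratio of the supremum to the norm tends to zero as $\theta\downarrow0$.
In a polynomially bounded o-minimal structure, a smooth definable
function on a connected open set that is flat at one point vanishes
identically \cite{miller}. So there is a least $k$ such that
$G=\partial_\theta^kF_{u(\theta)}|_{\theta=0}\not\equiv0$, and $G$ does
not vanish identically on $[-r,r]$. But
$k!\,\theta^{-k}F_{u(\theta)}\to G$ in $C^m$, a contradiction.

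The best constant $C_{0,r}$ is a definable function of $r$, so it is at
most $r^{-N_0}$ for some $N_0$ and all small $r$. Taylor's formula and
\eqref{eq:remez} give
\[
r^{N_0}\|F_u\|_{C^{N_0+1}}\le C\sum_{j\le N_0}|F_u^{(j)}(0)|
+Cr^{N_0+1}\|F_u\|_{C^{N_0+1}} .
\]
Fixing a small $r$, we get
$\|F_u\|_{C^{N_0+1}}\le C\sum_{j\le N_0}|F_u^{(j)}(0)|$. Hence
$\sigma\mapsto F_u(s\sigma)$ differs from its Taylor polynomial of degree
$N_0$ by a relative error $O(|s|)$ in $C^{N_0}[-1,1]$. That polynomial is
controlled by its $N_0$-jet at $\sigma=1$. So \eqref{eq:good} holds for
all sufficiently small $s$. \qed

\section{The smoothing estimate}\label{sec:smoothing}

We show that an average over nonexceptional parameters is almost
invariant under the motions at smaller scales. As in Christ \cite{ch85}
and \cite{cnsw}, we take a high power of $AA^*$. As in Tao--Wright
\cite{tw}, we describe it by the flows of two vector fields. In place of
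curvature, we use \eqref{eq:bern} to show that boundedly many commutators
control the others outside a small set.

\begin{proposition}\label{prop:smooth}
Let $0<r\le a/2$. Let $w(\sigma,y)$ be definable and supported in
$[1,2]\times\frac32Q$, with $|w|\le1$, and suppose that $w=0$ when
$r\sigma\in E_g(y)$. For either sign, put
\[
Af(y)=\int_1^2w(\sigma,y)f(g_{\pm r\sigma}(y))\,d\sigma .
\]
Then, for $|\tau|\le r/B$,
\[
\|(Af)\circ g_\tau-Af\|_{L^2(\frac32Q)}\le d^C(|\tau|/r)^c\|f\|_2 .
\]
\end{proposition}

We take the plus sign. On $[0,3]\times\frac74Q$ define
\[
X=\partial_\sigma,\qquad Y=\partial_\sigma-rW_{r\sigma}(y)\cdot\nabla_y .
\]
Their integral curves are the level sets of $y$ and of $g_{r\sigma}(y)$,
respectively. If $a=d^{-C}$ is small, then $\|DY\|\le1$, by Markov's
inequality in the polynomial case.

\subsection{Commutators at regular points}

A \emph{commutator} is a field $[X_1,[X_2,\dots,X_m]]$ with
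$X_i\in\{X,Y\}$ and length $1\le m\le m_*$. The constant $m_*$ is
fixed below. Let $K$ be a large integer. A point is \emph{regular} if
\begin{equation}\label{eq:regular}
|X\omega|\le K|\omega|\quad\text{and}\quad|Y\omega|\le K|\omega|
\end{equation}
there for every wedge product $\omega$ of commutators, differentiated
componentwise.

\begin{lemma}\label{lem:frame}
At a regular point, the span of the commutators has a basis
$E_1,\dots,E_q$, consisting of commutators of length at most $n+1$, in
which every commutator has coordinates $O(K^C)$.
\end{lemma}

\begin{proof}
Let $V_l(m)$ be the largest norm of a wedge of $l$ commutators of length
at most $m$, with $V_0=1$. By Cramer's rule it suffices to prove
$V_l(m_*)\le K^CV_l(l)$ for $l\le n+1$. Assume this for some $l\le n$. If
$V_l(l)=0$, then $V_{l+1}(m_*)=0$. Otherwise let
$\omega=E_1\wedge\dots\wedge E_l$ attain $V_l(l)$, and put
$\delta(Z)=|Z\wedge\omega|/|\omega|$ and
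$\delta_0=V_{l+1}(l+1)/|\omega|$.

The span of $l+1$ independent commutators $Z_i$ contains a unit vector
orthogonal to $E_1,\dots,E_l$. Contracting with that vector gives
\begin{equation}\label{eq:wedge}
|Z_0\wedge\dots\wedge Z_l|\le(l+1)V_l(m_*)\max_i\delta(Z_i)
\le K^C|\omega|\max_i\delta(Z_i).
\end{equation}
For $T\in\{X,Y\}$ and $Z$ of length less than $m_*$, the Lie derivative
satisfies
\[
[T,Z]\wedge\omega=\ad_T(Z\wedge\omega)-Z\wedge\ad_T\omega .
\]
The first term has norm at most $(K+C)\delta(Z)|\omega|$, by
\eqref{eq:regular} and $\|DT\|\le1$. Since $\delta([T,E_i])\le\delta_0$,
\eqref{eq:wedge} bounds the second by
$K^C|\omega|\max\{\delta(Z),\delta_0\}$. Induction on the length gives
$\delta(Z)\le K^C\delta_0$ for every commutator. Now \eqref{eq:wedge}
proves the assertion for $l+1$.
\end{proof}

The next lemma is an algebraic form of the passage from commutators to
Jacobians in \cite{cnsw}. For a word $X_1X_2\cdots$ in $X,Y$, consider the
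formal series
\begin{equation}\label{eq:Z}
Z_i(h)=e^{h_1\ad X_1}\cdots e^{h_{i-1}\ad X_{i-1}}X_i
\end{equation}
with coefficients in the free Lie algebra $\mathfrak f$ on $X,Y$.

\begin{lemma}\label{lem:free}
The Taylor coefficients of the wedges $Z_{i_1}\wedge\dots\wedge Z_{i_q}$,
taken over all words, span $\bigwedge^q\mathfrak f$.
\end{lemma}

\begin{proof}
Call their span $\mathcal S_q$, with $\mathcal S_0=\R$. Prefixing a
letter $T$ to a word shows that $\ad_T\mathcal S_q\subset\mathcal S_q$
and $T\wedge\mathcal S_{q-1}\subset\mathcal S_q$. Suppose that
$\mathcal S_{q-1}=\bigwedge^{q-1}\mathfrak f$. The space of $Z$ with
$Z\wedge\mathcal S_{q-1}\subset\mathcal S_q$ contains $X$ and $Y$, and is
invariant under $\ad_X$ and $\ad_Y$ by the Leibniz rule. It is therefore
all of $\mathfrak f$.
\end{proof}

Every word is obtained from an alternating word by setting some $h_i$
equal to zero. So we can fix $\nu$ and $L_0$, depending only on $n$, such
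that every wedge of at most $n+1$ commutators of length at most $n+1$ is
a fixed combination of Taylor coefficients of degree at most $L_0$ for
the word $YXY\cdots Y$ of length $2\nu-1$. Take $m_*=L_0+N_0+n+3$, and
then $\eta=K^{-C_1}$ with $C_1$ a sufficiently large integer. Let
$\Gamma(h)$ be the endpoint of the path that starts at $p_0$ and follows
$Y,X,\dots,Y$ for times $h_1,\dots,h_{2\nu-1}$.

\begin{lemma}\label{lem:control}
For each regular $p_0$ there is a subset of $[-\eta,\eta]^{2\nu-1}$, of
relative measure at most $C\eta^c$, outside which the following holds.
If the whole path is regular, then every commutator at $\Gamma(h)$ is a
combination of the vectors $\partial_{h_i}\Gamma(h)$ with coefficients
$O(\eta^{-C})$.
\end{lemma}

\begin{proof}
Take $E_1,\dots,E_q$ from Lemma~\ref{lem:frame} at $p_0$. By
\eqref{eq:regular} and Gr\"onwall's inequality, the norm of each wedge
changes by a factor at most $2$ along a regular path. So the $E_j$ have
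the property in Lemma~\ref{lem:frame} at every point of the path.

Let $\Phi^*$ denote pullback to $p_0$ along an initial part of the path.
While we follow $T$, the derivative of $\Phi^*Z$ is $\Phi^*[T,Z]$. Thus
the $\Phi^*E_j$ solve a linear system with coefficients $O(K^C)$. They
remain in the span of the $E_j(p_0)$, and in that basis
$\Phi^*Z=O(K^C)$ for every commutator $Z$.

The pullback of $\partial_{h_i}\Gamma$ is the pullback of $X_i$ under the
first $i-1$ flows. Expand it by Taylor's formula in
$h_{i-1},\dots,h_1$ successively. Each remainder involves only
commutators evaluated on the path. Hence it equals \eqref{eq:Z},
evaluated at $p_0$ and truncated at degree $L_0+1$, up to
$O(K^C\eta^{L_0+2})$. By the choice of $\nu$ and $L_0$, some $q$ of these
vectors, with indices depending only on $p_0$, have determinant
\[
P(h)+O(K^C\eta^{L_0+2})
\]
in the basis $E_j(p_0)$. Here $P$ is a polynomial of degree at most
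$L_0+1$, depending only on $p_0$, and one of its coefficients of degree at
most $L_0$ has modulus at least $c$. Thus $\sup|P|\ge c\eta^{L_0}$ on the
cube. By the Remez inequality, $|P|\ge\eta^{L_0+1}$ outside a set of
relative measure $C\eta^c$. Cramer's rule completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:smooth}}

By \eqref{eq:bern}, the first inequality in \eqref{eq:regular} fails on a
set of measure at most $d^C/K$ on each $X$-curve, and the second fails on
such a set on each $Y$-curve. The irregular set meets each curve of
either kind in at most $d^C$ intervals. So the regular points within time
$\eta$ of it along that curve have measure at most $d^C\eta$. By Schur's
test, the part of $A$ supported on any of these four sets has $L^2$ norm
at most $d^CK^{-1/2}$. After removing these parts, we may assume that both
arcs of half-length $\eta$ about each point where $w\ne0$ are regular.

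Divide $[1,2]$ into intervals $I$ of length $\eta$. Then $A$ is the
average of the operators $A_I$ obtained by averaging over $I$. We have
\[
(A_IA_I^*)^\nu u(y_0)
=\eta^{-2\nu}\int_{I^{2\nu}}\widetilde w(\sigma)u(y(\sigma))\,d\sigma .
\]
Here $(\sigma_{2\nu},y(\sigma))=\Gamma(h)$, with $p_0=(\sigma_1,y_0)$ and
$h_i=\sigma_{i+1}-\sigma_i$. The weight $\widetilde w$ is a product of
bounded Jacobians and the values of $w$ at the vertices of the path.

Where $\widetilde w\ne0$, the path is regular and \eqref{eq:good} holds
at its endpoint. The $y$-component of $(\ad X)^jY$ is
$-r^{j+1}\partial_s^jW_s$. Lemma~\ref{lem:control} therefore gives
\begin{equation}\label{eq:absorb}
rW_t(y(\sigma))=\sum_ic_i(\sigma,t)\,\partial_{\sigma_i}y(\sigma),
\qquad|c|\le d^C\eta^{-C}\qquad(|t|\le r/B),
\end{equation}
except on a set of relative measure $C\eta^c$. The set $\Sigma$ of
$\sigma$ for which \eqref{eq:absorb} is solvable for all these $t$ is
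definable, and so is the solution $c$ of least norm. For smooth $u$ and
$\sigma\in\Sigma$, \eqref{eq:W} gives
\[
\partial_t\bigl[u(g_t(y(\sigma)))\bigr]
=r^{-1}\sum_ic_i\,\partial_{\sigma_i}\bigl[u(g_t(y(\sigma)))\bigr].
\]
By Lemma~\ref{lem:tame}, $\mathbf1_\Sigma\widetilde wc_i$ has variation
at most $d^C\eta^{-C}$ in $\sigma_i$. Integrate by parts in $\sigma_i$,
and then integrate in $t$ from $0$ to $\tau$. With
$Vu=\mathbf1_{\frac32Q}(u\circ g_\tau-u)$, we obtain
\[
\|(A_IA_I^*)^\nu Vu\|_\infty\le\theta\|u\|_\infty,\qquad
\theta=C\eta^c+d^C\eta^{-C}|\tau|/r .
\]
For each $y_0$ this bounds the total variation of a measure, so it
extends to bounded Borel $u$. The operator has norm $O(1)$ on $L^1$, and
hence norm $O(\theta^{1/2})$ on $L^2$. The spectral theorem gives
\[
\|A_I^*v\|_2\le\|(A_IA_I^*)^\nu v\|_2^{1/(2\nu)}\|v\|_2^{1-1/(2\nu)},
\]
so $\|V^*A\|_{2\to2}\le C\theta^c$. Finally, if $u$ is supported in
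$\frac32Q$, then
\[
(V^*u)\circ g_\tau=u/\det Dg_\tau-u\circ g_\tau\quad\text{on }\tfrac32Q,
\]
and $\det Dg_\tau=1+O(|\tau|)$. The norm to be estimated is thus at most
$d^CK^{-1/2}+C\theta^c+C|\tau|$. Choose $K$ comparable to a small power
of $r/|\tau|$. If that ratio is bounded, there is nothing to prove. \qed

\section{Proof of Theorem~\ref{thm:poly} and the quasianalytic case}
\label{sec:poly}

We group the dyadic scales into blocks of length about $\log d$, and show
that the sum of the normalized blocks is bounded. The Littlewood--Paley
theory comes from a Markov semigroup built from $\gamma$ itself. A
semigroup adapted to the curve was used in the translation-invariant
setting by Parissis \cite{pa10}. To pass from $L^2$ to $L^p$ we use the
bootstrap argument of Nagel--Stein--Wainger \cite{nsw}.

\subsection{The semigroup}

Let $\Lambda$ be a power of two comparable to a large fixed power of $d$.
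For $0\le k\le k_0$, let $m_k$ be the probability measure
$dt/(2|t|\log\Lambda)$ on $a\Lambda^{-k-1}<|t|\le a\Lambda^{-k}$. No
bound below depends on $k_0$. Put $\chi(y)=\min\{1,(5-4|y|_\infty)_+\}$,
write $z=\gamma_t(y)$, and for definable $b$ with $|b|\le1$ set
\[
S_k[b]f(y)=\chi(y)\int b(t,y)f(z)\,dm_k(t).
\]
Let $\alpha$ be the indicator of $|t|\notin E_\gamma(y)$, and let $\beta$
be the indicator of $|t|\notin E_{\gamma^{-1}}(z)$.
Proposition~\ref{prop:scales} gives
\begin{equation}\label{eq:sparse}
\sum_kS_k[1-\alpha]1\le C,\qquad\sum_kS_k[1-\beta]^*1\le C .
\end{equation}
Since $E_g(y)$ has at most $d^C$ components, each of these sums has at
most $d^{C_2}$ nonzero terms at any point, with $C_2$ independent of
$\Lambda$.

Define a bounded self-adjoint operator $\LL$ by
\[
\langle\LL u,u\rangle=\|u\|_2^2+\sum_k4^k\mathcal E_k(u),\qquad
\mathcal E_k(u)=\iint\chi(y)|u(z)-u(y)|^2\,dm_k(t)\,dy .
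\]
For $k\in\mathbb Z$ put $\LL_k=4^{-k}\LL$, $P_k=e^{-\LL_k}$,
$P_k'=I-P_k$ and $\Delta_k=P_k-P_{k-1}$, so that $\sum_k\Delta_k=I$. The
semigroup $e^{-s(\LL-I)}$ is symmetric and Markovian. Each sum
$\sum\pm\Delta_k$ equals $\LL\int_0^\infty e^{-s\LL}\phi(s)\,ds$ with
$|\phi|\le1$. Stein's maximal theorem and his theorem on multipliers of
Laplace transform type \cite[Chapters~III--IV]{stein70} therefore give
\begin{equation}\label{eq:LP}
\Bigl\|\sup_k|P_kf|\Bigr\|_p
+\Bigl\|\Bigl(\sum_k|\Delta_kf|^2\Bigr)^{1/2}\Bigr\|_p\le C_p\|f\|_p .
\end{equation}
With $\Theta_k=\min\{\LL_k^{1/4},\LL_k^{-1/4}\}$, the spectral theorem
gives
\begin{equation}\label{eq:theta}
\sum_k\|\Theta_k\Delta_{k+j}f\|_2^2\le C2^{-c|j|}\|f\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:three}
If $\Lambda$ is large enough, then
\begin{align}
|\langle S_k[b]u-(S_k[b]1)u,v\rangle|
&\le\|\LL_k^{1/2}u\|_2\,\|(S_k[|b|]1)^{1/2}v\|_2,\label{eq:E1}\\
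\|\LL_k^{1/2}S_k[b]u\|_2&\le C\|S_k[b]u\|_2+d^{-C_2}\|u\|_2
&&\text{if }b=\alpha b,\label{eq:E2}\\
\|S_k[b]u\|_2&\le C\|\LL_k^{1/2}u\|_2
&&\text{if }b\in\{\sgn t,\alpha\sgn t\}.\label{eq:E3}
\end{align}
The same estimates hold for the adjoints $S_k[b]^*$, with $\beta$ in
place of $\alpha$.
\end{lemma}

\begin{proof}
Since $\mathcal E_k(u)\le\|\LL_k^{1/2}u\|_2^2$, \eqref{eq:E1} and its
adjoint version follow from the Cauchy--Schwarz inequality.

If $b=\alpha b$, then $S_k[b]$ is, up to a bounded factor, an average of
operators covered by Proposition~\ref{prop:smooth} with $g=\gamma$. For
$l\ge k+2$ this gives
\[
\mathcal E_l(S_k[b]u)\le d^C\Lambda^{-c(l-k-1)}\|u\|_2^2 .
\]
For $l\le k+1$ use $\mathcal E_l(S_k[b]u)\le C\|S_k[b]u\|_2^2$.
Multiplying by $4^{l-k}$ and summing proves \eqref{eq:E2}. For the
adjoint, take $g=\gamma^{-1}$ and write $\mathcal E_l$ in the variable
$z$.

In \eqref{eq:E3}, $b$ is odd in $t$ for fixed $y$. So $S_k[b]1=0$, and
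\eqref{eq:E1} applies. In the adjoint version, $b$ is odd for fixed $z$,
and $\chi(\gamma_t^{-1}z)\det D\gamma_t^{-1}(z)=\chi(z)+O(|t|)$. So
$|S_k[b]^*1|\le C2^{-k}$. This suffices because
$2^{-k}\|u\|_2\le\|\LL_k^{1/2}u\|_2$.
\end{proof}

The estimates \eqref{eq:sparse}--\eqref{eq:E3} are symmetric under taking
adjoints and exchanging $\alpha$ with $\beta$. Hence so is everything
that we deduce from them.

\subsection{The positive operators}

The exceptional scales turn out to need no cancellation.

\begin{lemma}\label{lem:positive}
The operator $\Pi=\sum_kS_k[1-\alpha\beta]$ and the maximal operator
$\sup_k|S_k[1]f|$ have norms at most $C$ on $L^p$, for every
$1<p<\infty$.
\end{lemma}

\begin{proof}
We treat two cases at once:
\[
b=\beta,\quad\mathcal T(f_k)=\sup_k|f_k|,\qquad\text{or}\qquad
b=(1-\alpha)\beta,\quad\mathcal T(f_k)=\Bigl|\sum_kf_k\Bigr| .
\]
We claim that
\begin{equation}\label{eq:claim}
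\|\mathcal T(S_k[b]f)\|_q\le C_q\|f\|_q\qquad(1<q\le\infty).
\end{equation}
For $q=\infty$ this follows from \eqref{eq:sparse}. Put $e_k=S_k[b]1$ and
\[
R_k=S_k[b]-e_kP_k=(S_k[b]-e_k)P_k+S_k[b]P_k' .
\]
Since $\mathcal T(e_kP_kf)\le C\sup_k|P_kf|$, it is enough to bound
$\mathcal T(R_kf)$.

Apply \eqref{eq:E1} to the first part of $R_k$ and the adjoint version of
\eqref{eq:E2} to the second. Note that $S_k[b]^*v$ depends only on the
values of $v$ where $e_k>0$, and that
$\|S_k[b]^*v\|_2\le C\|e_k^{1/2}v\|_2$. We obtain
\[
|\langle R_ku,v\rangle|\le C\|\Theta_ku\|_2\,\|\tilde e_k^{1/2}v\|_2,
\qquad\tilde e_k=e_k+d^{-C_2}\mathbf1_{e_k>0}.
\]
In the first case $\tilde e_k\le2$, and in the second
$\sum_k\tilde e_k\le C$. In both, \eqref{eq:theta} gives
\begin{equation}\label{eq:decay}
\|\mathcal T(R_k\Delta_{k+j}f)\|_2\le C2^{-c|j|}\|f\|_2 .
\end{equation}
Summing in $j$ proves \eqref{eq:claim} for $q=2$.

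Suppose that \eqref{eq:claim} holds for some $q\le2$. By positivity, the
map $(f_k)\mapsto\mathcal T(R_kf_k)$ is bounded from $L^q(\ell^\infty)$
to $L^q$. It is also bounded from $L^1(\ell^1)$ to $L^1$. So it is
bounded from $L^s(\ell^2)$ to $L^s$, where $2/s=1+1/q$. By \eqref{eq:LP},
$\|\mathcal T(R_k\Delta_{k+j}f)\|_s\le C\|f\|_s$. Interpolating with
\eqref{eq:decay} and summing in $j$ gives \eqref{eq:claim} for all
exponents in $(s,2]$. Iteration proves the claim.

By \eqref{eq:sparse} and Schur's test, $\sum_kS_k[(1-\alpha)(1-\beta)]$ is
bounded on every $L^p$. The second case of \eqref{eq:claim} bounds
$\sum_kS_k[(1-\alpha)\beta]$, and its adjoint version bounds
$\sum_kS_k[\alpha(1-\beta)]$. So $\Pi$ is bounded. Finally,
$|S_k[1]f|\le|S_k[\beta]f|+\Pi|f|$.
\end{proof}

\subsection{The Hilbert transform}

Write $S_k[\sgn]=G_k+B_k$, where
\[
G_k=P_kS_k[\sgn]P_k+P_k'S_k[\alpha\sgn]P_k+P_kS_k[\beta\sgn]P_k'
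+P_k'S_k[\alpha\beta\sgn]P_k' .
\]
With $f^*=|f|+\sup_k|P_kf|$, we have
$\sum_k|\langle B_kf,v\rangle|\le3\langle\Pi f^*,v^*\rangle$. So
$\sum_kB_k$ is bounded on $L^p$.

Let $S$ be the middle factor in one of the four terms of $G_k$. By
Lemma~\ref{lem:three}, $S\LL_k^{\pm1/2}$ is bounded on $L^2$, with the
minus sign if $P_k$ stands to the right of $S$ and the plus sign if
$P_k'$ does. Likewise $\LL_k^{\pm1/2}S$ is bounded, with the sign
determined by the factor on the left. By the three lines lemma,
$\LL_k^{\pm1/4}S\LL_k^{\pm1/4}$ is bounded with these two signs. Hence
\[
|\langle G_ku,v\rangle|\le C\|\Theta_ku\|_2\|\Theta_kv\|_2 .
\]
By \eqref{eq:theta}, $\sum_k\Delta_{k+i}G_k\Delta_{k+j}$ has norm
$O(2^{-c(|i|+|j|)})$ on $L^2$.

By Lemma~\ref{lem:positive}, \eqref{eq:LP} and the vector-valued
interpolation used above, $(f_k)\mapsto(G_kf_k)$ is bounded on
$L^p(\ell^2)$ for $1<p\le2$. So \eqref{eq:LP} and its dual bound
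$\sum_k\Delta_{k+i}G_k\Delta_{k+j}$ on $L^p$, uniformly in $i,j$.
Interpolate, sum in $i$ and $j$, and use the adjoint for $p>2$. We
conclude that
\[
\Bigl\|\sum_{k\le k_0}S_k[\sgn]\Bigr\|_{p\to p}\le C .
\]
For $f\in C^1$, the part of $\HH_\gamma f$ with $|t|\le a$ is the limit
on $Q$ of $2\log\Lambda\sum_{k\le k_0}S_k[\sgn]f$. By \eqref{eq:norm},
the part with $|t|>a$ has norm $O(\log(1/a))$. Both contributions are
$O(\log d)$. This proves the bounds for $\HH_\gamma$ in
Theorem~\ref{thm:poly} and Theorem~\ref{thm:dc}(1). The bound for
$\MM_\gamma$ follows from Lemma~\ref{lem:positive}, since on $Q$
\[
\MM_\gamma f\le C(\log\Lambda)\sup_kS_k[1]|f|
+a^{-1}\int_{-1}^1|f\circ\gamma_t|\,dt .
\]

For optimality in Theorem~\ref{thm:poly}, take from \cite{pa08} a real
polynomial $\psi$ of degree at most $d$ with $\psi(0)=0$ and
$|m_\psi(1)|\ge c\log d$. For small $\ve$, the family
$\gamma_t(x)=x+\ve\psi(t)e_1$ satisfies \eqref{eq:norm}. If $f$ is a
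fixed cutoff times $e^{ix_1/\ve}$, with the cutoff equal to one on $2Q$,
then $\HH_\gamma f=m_\psi(1)f$ on $Q$. \qed

\section{Proof of Theorem~\ref{thm:dc} in the nonquasianalytic case}
\label{sec:dc}

For the upper bound we approximate $\gamma$ by Taylor polynomials on
small cubes, as in Wang--Zhang \cite{wz26}. Theorem~\ref{thm:poly} allows
the degree to grow with $\lambda$. For sharpness we use a second variable
to place a different phase at each frequency.

\subsection{Estimates for the rate}

The ratios $M_{N-1}/M_N$ are nonincreasing and summable. So
$M_N/M_{N-1}\ge cN$, and
\begin{equation}\label{eq:MN}
N^{-1}\log M_N\ge\log N-C .
\end{equation}
Since $L/N+\log N\ge\log L$, we get $\Omega_M(L)\ge\log L-C$. Fixing $N$
in \eqref{eq:rate} shows that $\Omega_M(L)=o(L)$. By \eqref{eq:MN} we
also have $\Omega_M(4L)\le4\Omega_M(L)+C$.

\subsection{The upper bound}

Put $\Omega=\Omega_M(\log\lambda)$. Choose $N$ for which the quotient in
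\eqref{eq:rate} is at most $\Omega+1$, and let
$r=\ve_0(\lambda M_N)^{-1/N}$, where $\ve_0=\ve_0(\gamma)$ is small. For
large $\lambda$,
\[
N\ge3,\qquad\lambda^{-1}\le r\le\tfrac12,\qquad
\log N+\log(1/r)\le C\Omega .
\]
The part of $\HH_\gamma$ with $|t|\ge r/2$ has norm $O(\Omega)$.

For $x_0\in Q$, let
$\tilde\gamma_t(x)=r^{-1}(\gamma_{rt/2}(x_0+rx)-x_0)$. It satisfies
\eqref{eq:norm} with $1/4$ in place of $1/2$, and its derivatives of order
$N$ are at most $K(K\ve_0)^N/(r\lambda)$. If $\ve_0$ is small, its Taylor
polynomial $\pi$ of degree $N-1$ at the origin satisfies
\[
|\partial_t(\tilde\gamma-\pi)|+\|D_x\partial_t(\tilde\gamma-\pi)\|
\le(4r\lambda)^{-1}\le\tfrac14 .
\]
Also $\pi_0(x)=x$. So $\pi$ is a family of curves, and
Theorem~\ref{thm:poly} bounds $\HH_\pi$ by $C\log N$. The convex
combinations of $\tilde\gamma_t$ and $\pi_t$ are uniformly bi-Lipschitz
for $|t|\le1$. Hence, with $\tilde f(x)=f(x_0+rx)$,
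\[
\|\tilde f\circ\tilde\gamma_t-\tilde f\circ\pi_t\|_{L^p(Q)}
\le\frac{C|t|}{r\lambda}\|\nabla\tilde f\|_{L^p(2Q)} .
\]
Therefore
\[
\|\HH_{\tilde\gamma}\tilde f\|_{L^p(Q)}
\le C\Omega\|\tilde f\|_{L^p(2Q)}
+C(r\lambda)^{-1}\|\nabla\tilde f\|_{L^p(2Q)} .
\]
Undo the scaling and sum the $p$th powers over cubes $x_0+rQ$ that cover
$Q$ and whose doubles have bounded overlap. This proves \eqref{eq:dc}.
Bernstein's inequality gives the bound for $\NN_{\gamma,p}$.

\subsection{Sharpness}

Apply \cite[Theorem~1.3.5]{hor1} with the widths $\delta$ and
$\min\{\delta,M_{j-1}/M_j\}$, $j\ge1$, whose sum tends to zero with
$\delta$. We obtain $\beta_k\in C_c^\infty((2^{-k-1},2^{-k}))$ and points
$b_k$ with
\[
0\le\beta_k\le1=\beta_k(b_k),\qquad\|\beta_k^{(j)}\|_\infty\le C_k2^jM_j .
\]
Choose $\lambda_k\to\infty$ so fast that $\sum_kC_k\lambda_k^{-1/2}$ is
small and $\beta_k\ge1/2$ within distance $1/\lambda_k$ of $b_k$. Put
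$R_k=\exp\Omega_M(\frac12\log\lambda_k)$, so that
$R_k^i\le\lambda_k^{1/2}M_i$ for all $i\ge0$. Define
\[
\gamma_t(x)=x+\Psi(t,x_2)e_1,\qquad
\Psi(t,x_2)=\sum_{k\ge1}\lambda_k^{-1}\beta_k(x_2)\Si(R_kt),
\]
where $\Si(s)=\int_0^s u^{-1}\sin u\,du$. The function $\Si$ and all its
derivatives are bounded by $2$. Since $M_iM_j\le M_{i+j}$,
\[
|\partial_t^i\partial_{x_2}^j\Psi|
\le2^{j+1}M_{i+j}\sum_kC_k\lambda_k^{-1/2}.
\]
So $\gamma$ is a family of curves in $\CM$.

Take a Schwartz function $u$ with spectrum in $[-1,1]$ and $u\ge1$ on
$[-1,1]$, and let
\[
f(x)=e^{i\lambda_kx_1}u(\lambda_k(x_2-b_k))\prod_{j\ne2}u(x_j).
\]
For large $k$ its spectrum lies in $\{|\xi|\le3\lambda_k\}$, and
$\|f\|_p\approx\lambda_k^{-1/p}$. The function $\Si$ is odd, and
$\Si(s)=\pi/2+O(1/s)$ for $s\ge1$. For $x\in Q$ with
$|x_2-b_k|\le1/\lambda_k$, it follows that
\[
\HH_\gamma f(x)=2i\sin\bigl(\tfrac\pi2\beta_k(x_2)\bigr)f(x)\log R_k
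+O(1+\lambda_k^{-1}\log R_k).
\]
Hence $\NN_{\gamma,p}(3\lambda_k)\ge c\log R_k\ge
c\,\Omega_M(\log(3\lambda_k))$ for large $k$. This completes the proof of
Theorem~\ref{thm:dc}. \qed

\subsection{Proofs of the corollaries}

If $\log M_N=O(N\log N)$, take $N=\lceil L\rceil$ in \eqref{eq:rate}.
With the lower bound above, this gives $\Omega_M(L)\approx\log L$. If
$M_N=e^{cN^\alpha}$, the infimum of $L/N+cN^{\alpha-1}$ is comparable to
$L^{1-1/\alpha}$. This proves Corollary~\ref{cor:gevrey}. For
Corollary~\ref{cor:fields}, apply Theorem~\ref{thm:dc}(1) to
$\gamma_t(x)=x+\ve tv(x)$. \qed

\end{document}
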